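\documentclass[a4paper,12pt,leqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\unit}{\boldsymbol 1}
\newcommand{\trip}{|\!|\!|}
\newcommand{\dual}[2]{\langle#1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Convolution Operators on $\ell^p$\\ which are not Pseudomeasures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

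\begin{abstract}
We construct a finitely presented group $G$ and a function on $G$ which is a bounded convolution operator on $\ell^p(G)$ for all $1<p<\infty$, but which for no $p\neq2$ lies in the weak$^*$ closed span of the translations. Hence $CV_p(G)\neq PM_p(G)$, which answers a question going back to Herz. The starting point is that, for $p\neq2$, the spherical functions $z^{|g|}$ have Schur multiplier norm one on $\ell^p$ for all small complex $z$. The same fact shows that $CV_p=PM_p$ for discrete groups acting metrically properly on CAT(0) cube complexes of any dimension.
\end{abstract}

\section*{Introduction}

Let $G$ be a locally compact group, let $1<p<\infty$ and let $p'$ be the conjugate exponent. The algebra $CV_p(G)$ of \emph{convolution operators} consists of the bounded operators on $L^p(G)$ which commute with right translations. The algebra $PM_p(G)$ of \emph{$p$-pseudomeasures} is the weak$^*$ closed span of the left translations $\lambda(g)$, where the bounded operators are regarded as the dual of $L^p(G)\hat\otimes L^{p'}(G)$. It is the dual of the Fig\`a-Talamanca--Herz algebra $A_p(G)$, which for $p=2$ is the Fourier algebra. Clearly
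\begin{equation*}
PM_p(G)\subseteq CV_p(G),
\end{equation*}
and for $p=2$ both sides are the group von Neumann algebra. The question whether equality always holds goes back to the work of Fig\`a-Talamanca~\cite{FT}, Eymard~\cite{Eym} and Herz~\cite{Her} (cf.~\cite{Cow,Der,DS}).

Herz proved equality for amenable groups. The later general results use \emph{Herz--Schur multipliers}, which act on $CV_p(G)$ and can be used to cut a convolution operator down to compact support. In this way Cowling~\cite{Cow} obtained equality for weakly amenable groups. By~\cite{DCH,CH} these include the simple Lie groups of real rank one with finite center. The argument extends to groups with the approximation property of Haagerup and Kraus~\cite{HK} (cf.~\cite{Cow,DS}), and to groups with a weaker property depending on $p$ (cf.~\cite{Ver}). Lafforgue and de la Salle~\cite{LdlS} showed that $SL_3(\Z)$ does not have the approximation property. This limits the method, but it does not produce a convolution operator outside $PM_p$, and no such operator seems to have been known on any group. The main result (cf.~Theorem~\ref{main} and Corollary~\ref{fp}) provides one.

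\begin{theorem}\label{T1}
There are a finitely presented discrete group $G$ and a real function $T$ on $G$ such that
\begin{itemize}
\item[(i)] convolution by $T$ is bounded on $\ell^p(G)$ for every $1<p<\infty$;
\item[(ii)] $T\notin PM_p(G)$ for every $1<p<\infty$ with $p\neq2$.
\end{itemize}
\end{theorem}

The bicommutant of $\lambda(G)$ on $\ell^p(G)$ is $CV_p(G)$ (cf.~\cite{DS}). So the bicommutant theorem fails for the regular representation of $G$ on $\ell^p(G)$ whenever $p\neq2$.

The multipliers behind weak amenability in rank one are made from spherical functions. Steenstrup~\cite{Ste} computed their multiplier norms on $SO_0(1,n)$, and found that these exceed one as soon as the parameter is neither real nor imaginary. On the tree of infinite degree the spherical functions are $z^{d(x,y)}$, and for $|z|<1$ their Schur norm is $|1-z^2|/(1-|z|^2)$ by~\cite{HSS}. This equals one only for real $z$. In section~\ref{schur} we show that the situation on $\ell^p$ is different (cf.~Propositions~\ref{disc} and~\ref{cubes}).

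\begin{theorem}\label{T2}
Let $1<p<\infty$ with $p\neq2$.
\begin{itemize}
\item[(i)] There is $r_p>0$ with the following property. If $d$ is the graph distance on a finite product of complete graphs, or on the $1$-skeleton of a CAT(0) cube complex, then $z^d$ is a Schur multiplier of norm one on the bounded operators on $\ell^p$ for all complex $z$ with $|z|\leq r_p$.
\item[(ii)] If a discrete group $G$ acts metrically properly on a CAT(0) cube complex, possibly of infinite dimension, then $CV_p(G)=PM_p(G)$.
\end{itemize}
\end{theorem}

Part (ii) applies to Thompson's groups~\cite{Far} and to the non-exact groups of Osajda~\cite{Osa}, which do not have the approximation property.

Part (i) is the only place where $p\neq2$ enters the proof of Theorem~\ref{T1}. It implies that the sum of a convolution operator over a finite subgroup $W$ changes little, on average, when $W$ is enlarged by one of many subgroups which commute modulo $W$. In sections~\ref{graphs} and~\ref{group} we build a group in which such sums can be moved off to infinity in small steps. This gives a weak$^*$ continuous functional which vanishes on all translations. In section~\ref{operator} we show that it does not vanish on a certain weighted Euler characteristic $T$ of averaging operators. The boundedness of $T$ is reduced, by CAT(0) geometry, to an estimate in finite Heisenberg groups. The group is made for this purpose, and the method says nothing about $SL_3(\Z)$ or about connected groups.

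Several ideas are borrowed. Extracting the part of degree one from a holomorphic family of operators is the mechanism of Pisier's theorem on $K$-convexity~\cite{Pis}. Telescoping sums of averages come from Lafforgue's strong property~(T)~\cite{Laf,LdlS}, and Oppenheim~\cite{Opp} moves averages between abelian subgroups by way of Heisenberg groups. The near orthogonality of averages over large finite subgroups is used by Dymara and Januszkiewicz~\cite{DJ} and by Ershov and Jaikin-Zapirain~\cite{EJ}. The bilinear maps in Lemma~\ref{heis} are those of Delsarte~\cite{Del}.

\section{Schur multipliers on \texorpdfstring{$\ell^p$}{lp}}
\label{schur}

From now on all groups are discrete. We identify $S\in CV_p(G)$ with the function $S\delta_e$, so that the matrix of $S$ is $(S(xy^{-1}))_{x,y\in G}$, and we write $\|S\|$ for its operator norm. If $S$ is supported in a subgroup, this norm can be computed in the subgroup. For a finitely supported function $u$ on $G$ put
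\begin{equation*}
\dual Su=\sum_{g\in G}S(g)u(g),\qquad
\trip u\trip_p=\sup\{|\dual Su|: S\in CV_p(G),\ \|S\|\leq1\}.
\end{equation*}
For a finite subgroup $H$ put $E_H=|H|^{-1}\unit_H$. As an operator, $E_H$ averages over the cosets $Hg$.

Call a kernel $k:X\times X\to\C$ \emph{$p$-contractive} if entrywise multiplication by $k$ does not increase the norm of any operator on $\ell^p(F)$, for any finite $F\subseteq X$. It then does not increase the norm of any operator on $\ell^p(X)$ either. Products and convex combinations of $p$-contractive kernels are $p$-contractive.

For a map $\phi$ defined on $X$, let $d_\phi(x,y)$ be $0$ if $\phi(x)=\phi(y)$ and $1$ otherwise. Let $\cD_p$ be the set of $z\in\C$ such that $z^{d_\phi}$ is $p$-contractive for all $X$ and $\phi$. Here $0^0=1$.

\begin{proposition}\label{disc}
The set $\cD_p$ is convex and contains $1$. If $p\neq2$, it contains a disc $\{|z|\leq r_p\}$ with $r_p>0$.
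\end{proposition}

\begin{proof}
The kernel $z^{d_\phi}$ is affine and multiplicative in $z$. Hence $\cD_p$ is convex and closed under products, and clearly $1\in\cD_p$.

Let $\xi$ be a random variable taking the values $c$ and $2ic$ with equal probability, where $c^p=2/(1+2^p)$, and put $\xi^*=|\xi|^{p-2}\bar\xi$. Then
\begin{equation*}
\EE|\xi|^p=\EE|\xi^*|^{p'}=\EE(\xi\xi^*)=1,\qquad
z_0:=\EE\xi\cdot\EE\xi^*=\frac12+i\,\frac{1-2^{p-2}}{1+2^p}.
\end{equation*}
Let $\phi$ be a map on a finite set $F$. Take an independent copy $\xi_t$ of $\xi$ for each value $t$ of $\phi$, and put $\Xi(x)=\xi_{\phi(x)}$ and $\Xi^*(x)=\xi^*_{\phi(x)}$. For an operator $A$ on $\ell^p(F)$ and functions $f,h$ on $F$ we have
\begin{equation*}
\sum_{x,y}z_0^{d_\phi(x,y)}A(x,y)f(y)h(x)=\EE\dual{A(\Xi f)}{\Xi^*h}.
\end{equation*}
By H\"older's inequality the modulus of the right hand side is at most
\begin{equation*}
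\|A\|\,\big(\EE\|\Xi f\|_p^p\big)^{1/p}\big(\EE\|\Xi^*h\|_{p'}^{p'}\big)^{1/p'}=\|A\|\|f\|_p\|h\|_{p'}.
\end{equation*}
Thus $z_0\in\cD_p$. If $p\neq2$, then $z_0$ is not real, so its powers do not lie in any closed half-plane with $0$ on its boundary. Their convex hull is therefore a neighborhood of $0$.
\end{proof}

The distances in Theorem~\ref{T2}~(i) are sums of kernels $d_\phi$, one for each coordinate or hyperplane, and only finitely many of these are non-zero on a given finite set. So Theorem~\ref{T2}~(i) follows.

\begin{corollary}\label{check}
Let $p\neq2$. Let $Q$ be a finite subgroup of $G$, let $W$ be a normal subgroup of $Q$, and let $W_1,\dots,W_m\supseteq W$ be subgroups such that $Q/W$ is the direct product of the groups $W_i/W$. Then
\begin{equation*}
\trip\sum_{i=1}^m(\unit_{W_i}-\unit_W)\trip_p\leq\frac1{r_p}.
\end{equation*}
\end{corollary}

\begin{proof}
For $g\in Q$ let $|g|$ be the number of non-trivial coordinates of $gW$. For $|z|\leq r_p$ the kernel $z^{|xy^{-1}|}$ on $Q$ is $p$-contractive. Multiply the compression of $S\in CV_p(G)$ to $\ell^p(Q)$ by this kernel, and apply the result to a constant function. This gives
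\begin{equation*}
\Big|\sum_{g\in Q}S(g)z^{|g|}\Big|\leq\|S\|\qquad(|z|\leq r_p).
\end{equation*}
The coefficient of $z$ is $\dual S{\sum_i(\unit_{W_i}-\unit_W)}$, and Cauchy's estimate applies.
\end{proof}

\begin{proposition}\label{cubes}
Let $G$ act on a CAT(0) cube complex with a vertex $x_0$, and put $|g|=d(gx_0,x_0)$. If the sets $\{g:|g|\leq k\}$ are finite, then $CV_p(G)=PM_p(G)$.
\end{proposition}

\begin{proof}
We may assume $p\neq2$. Let $S\in CV_p(G)$ and put $S_z(g)=z^{|g|}S(g)$. Then $\|S_z\|\leq\|S\|$ for $z\in\cD_p$. Let $\omega$ be a weak$^*$ continuous functional vanishing on $PM_p(G)$. It is a norm limit of finite combinations of matrix entries, so $z\mapsto\omega(S_z)$ is a uniform limit of polynomials on $\cD_p$. For $|z|<r_p$ the Taylor series of $S_z$ converges in norm and has finitely supported coefficients, so $\omega(S_z)=0$. Since $\cD_p$ is convex with non-empty interior, $\omega(S_z)=0$ on all of $\cD_p$. Now take $z=1$.
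\end{proof}

\section{Groups associated with graphs of girth eight}
\label{graphs}

In this section $\cG$ is a finite graph without isolated vertices, all of whose cycles have length at least $8$. We write $a\sim b$ for adjacency. Suppose we are given a finite abelian group $B$ and, for each vertex $a$, a non-trivial finite abelian group $Z_a$. Put
\begin{equation*}
W_a=B\times Z_a,\qquad W_{ab}=B\times Z_a\times Z_b\qquad(a\sim b).
\end{equation*}
Suppose further that for each vertex $b$ we are given a group $Q_b$, possibly infinite, which contains $W_b$ as a central subgroup and contains $Z_a$ for every $a\sim b$. We assume that
\begin{equation}\label{indep}
x_1\cdots x_l\notin W_b\qquad(1\leq l\leq3,\ x_i\in Z_{a_i}\setminus\{e\})
\end{equation}
whenever $a_1,\dots,a_l$ are distinct neighbors of $b$. Then $W_{ab}$ is a subgroup of both $Q_a$ and $Q_b$. Let $G$ be the free product of the groups $Q_b$, with all copies of $B$ identified and all copies of each $Z_a$ identified.

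Let $Y$ be the $2$-complex with vertices $o$, $v_a$, $v_{ab}=v_{ba}$ and $q_a$, and with the following two Euclidean triangles for each ordered pair $a\sim b$:
\begin{align*}
&(o,v_a,v_{ab})\quad\text{with angles}\quad(\pi/8,\ \pi/2,\ 3\pi/8),\\
&(q_a,v_a,v_{ab})\quad\text{with angles}\quad(\pi/4,\ \pi/2,\ \pi/4).
\end{align*}
Their common side has length $1$. Attach the groups $B$, $W_a$, $W_{ab}$, $Q_a$ to the vertices $o$, $v_a$, $v_{ab}$, $q_a$, and attach to each simplex the smallest of the groups of its vertices. For $y\in Y$ let $G_y$ be the group of the simplex which has $y$ in its interior.

We use the following theorem (cf.~\cite[II.12.28 and II.5.6]{BH}). Consider a simple complex of groups over a finite, simply connected, piecewise Euclidean $2$-complex. If the link of each vertex in its local development has no cycle shorter than $2\pi$, then the local groups embed in their direct limit, and the development is a complete CAT(0) space.

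\begin{proposition}\label{cat0}
\leavevmode
\begin{itemize}
\item[(i)] Each $Q_b$ embeds in $G$. The group $G$ acts isometrically on a complete CAT(0) complex $X$ containing $Y$ as a convex subcomplex. Every orbit meets $Y$ exactly once, and the stabilizer of $y\in Y$ is $G_y$.
\item[(ii)] If a subgroup $H\subseteq Q_b$ is contained in no $W_{ab}$ with $a\sim b$, then $q_b$ is the only point of $Y$ fixed by $H$.
\item[(iii)] If $g\in W_a\setminus B$, then the vertices of $Y$ fixed by $g$ are $v_a$, $q_a$, and $v_{ab}$, $q_b$ for $b\sim a$.
\item[(iv)] If $1\leq l\leq3$, the vertices $a_1,\dots,a_l$ are distinct and pairwise non-adjacent, and $x_i\in Z_{a_i}\setminus\{e\}$, then $x_1\cdots x_l\notin B$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) The complex $Y$ is a cone over the subdivided graph $\cG$, with cones attached along stars, so it is contractible. The links in the local developments are as follows.
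\begin{itemize}
\item At $o$ the link is the subdivision of $\cG$, with edges of length $\pi/8$. A cycle has at least $16$ edges.
\item At $v_a$ it is a complete bipartite graph with edges of length $\pi/2$. One side consists of the $v_{ab}$, the other of $q_a$ and the translates of $o$.
\item At $v_{ab}$ it consists of a complete bipartite graph between the translates of $v_a$ and those of $v_b$, together with $q_a$ and $q_b$. The edges of the bipartite graph have length $3\pi/4$, with the translates of $o$ as midpoints. The vertex $q_a$ is joined to each translate of $v_a$ by an edge of length $\pi/4$, and similarly for $q_b$. A cycle contains either at least four long edges, or at least two long and two short ones.
\item At $q_b$ it is the incidence graph of the \emph{points} $gW_b$ and the \emph{lines} $gW_{ab}$, where $g\in Q_b$ and $a\sim b$. The edges have length $\pi/4$, and by~\eqref{indep} a cycle has at least $8$ edges.
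\end{itemize}
So the quoted theorem applies. The quotient map $X\to Y$ is a retraction which does not increase lengths. Since geodesics in $X$ are unique, $Y$ is convex.

(ii) and (iii). The fixed points in $Y$ of a subgroup form a convex, hence connected, subcomplex. In (ii) no vertex adjacent to $q_b$ is fixed. In (iii) the listed vertices are fixed. The other vertices adjacent to them are $o$, $v_b$ and $v_{bc}$ with $a\sim b\sim c\neq a$, and these are not fixed, by~\eqref{indep}.

(iv) For $x\in Z_a\setminus\{e\}$ the path from $o$ through $v_a$ to $xo$ makes the angle $\pi$ at $v_a$, so it is a geodesic. If $x_1\cdots x_l\in B$, then $l\geq2$, and $o,x_1o,\dots,x_1\cdots x_{l-1}o$ are the corners of a geodesic bigon or triangle. All its angles are at least $\pi/2$, because the $a_i$ are at distance at least $2$ in $\cG$. This is impossible in a CAT(0) space.
\end{proof}

For a finite subgroup $H$ which is contained in some $Q_b$, put
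\begin{equation}\label{epsH}
\eps(H)=\max_{b,D}\frac{3\deg b}{[H:H\cap D]}.
\end{equation}
Here $b$ runs over the vertices with $H\subseteq Q_b$, and $D$ over those of the groups $B$, $W_a$, $W_{ac}$ which are contained in $Q_b$ and do not contain $H$. The maximum of the empty set is $0$. For $g\in G$ let $y(g)$ be the point of $Y$ nearest to $go$.

\begin{lemma}\label{colour}
Let $H$ be a finite subgroup of some $Q_b$. For every coset $Hg$ there is a point $y\in Y$ with $H\subseteq G_y$, such that $y(x)=y$ for all but at most $\eps(H)|H|$ elements $x\in Hg$.
\end{lemma}

\begin{proof}
Among the points of $Y$ fixed by $H$, let $y$ be the one nearest to $go$. For $h\in H$ we have $y(h^{-1}g)=y$ if and only if $y$ is the point of $hY$ nearest to $go$. Call $h$ \emph{bad} if this fails. If $y=go$, no element is bad, so assume $y\neq go$.

Let $\Sigma$ be the space of directions of $X$ at $y$, and let $L\subseteq\Sigma$ consist of the directions into $Y$. Let $\eta$ be the direction towards $go$, and let $U$ be the open ball of radius $\pi/2$ around $\eta$. A point of a convex set is nearest to $go$ exactly when all directions into the set make an angle at least $\pi/2$ with the direction towards $go$. Hence $U$ contains no point of $L$ fixed by $H$, and $h$ is bad if and only if $hL$ meets $U$.

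It follows that for $\zeta\in U$ the set $\{h\in H:\zeta\in hL\}$ is either empty or a coset of $H\cap D$. Here $D\subseteq G_y$ is the group of an edge or a triangle containing $y$, and $H\not\subseteq D$. Choose $b$ with $G_y\subseteq Q_b$, taking the obvious one if $y$ is a vertex of the form $q_b$. It now suffices to find a set $F\subseteq U$ of at most $3\deg b$ points, such that every $hL$ which meets $U$ also meets $F$.

The point $y$ is neither $o$ nor an interior point of a triangle, since in those cases $\Sigma=L$ would be fixed by $H$. Four cases remain.

If $y$ is an interior point of an edge, then $\Sigma$ is a union of arcs joining two poles. The poles lie in $L$ and are fixed by $H$, so $U$ lies inside one arc. Each $hL$ is a union of arcs, and we take $F=\{\eta\}$.

If $y=v_a$, then any two vertices of $\Sigma$ in $U$ are adjacent, so there are at most two. Let $F$ consist of these and $\eta$. A subgraph which meets $U$ contains a point of $F$.

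If $y=v_{ac}$, we do not count the translates of $o$ as vertices of $\Sigma$. Each $hL$ is still a subgraph. The directions towards $q_a$ and $q_c$ lie in $L$ and are fixed by $H$, so they are not in $U$. Two vertices in $U$ are therefore joined by a path of long edges of length less than $\pi$, that is, by a single long edge. So there are at most two, and we choose $F$ as before.

If $y=q_b$, then $\eta$ lies on an edge joining a point $x$ and a line $\ell$, and $\ell\in U$. Every line in $U$ passes through $x$, and every point in $U$ lies on $\ell$. Let $F$ be the set of lines in $U$, so that $|F|\leq\deg b$. Each $hL$ consists of one point, all the lines through it and the edges between them. If it meets $U$, it contains a vertex of $U$, and hence a line in $F$.
\end{proof}

Put $\bar p=\max(p,p')$.

\begin{proposition}\label{local}
Let $S=\sum_i\tau_iE_{H_i}$ be a finite sum, where $\tau_i\in\C$ and each $H_i$ is a finite subgroup of some $Q_b$. For $y\in Y$ let $S^y$ be the sum of those $\tau_iE_{H_i}$ for which $H_i\subseteq G_y$. Then
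\begin{equation*}
\|S\|\leq\max_{y\in Y}\|S^y\|+2\sum_i|\tau_i|\,\eps(H_i)^{1/\bar p}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $P_y$ be multiplication by the indicator function of $\{g:y(g)=y\}$. These sets partition $G$, so $\sum_yP_yS^yP_y$ has norm at most $\max_y\|S^y\|$. Moreover,
\begin{equation*}
S-\sum_yP_yS^yP_y=\sum_i\tau_i\Big(E_{H_i}-\sum_{y:\,H_i\subseteq G_y}P_yE_{H_i}P_y\Big).
\end{equation*}
The operator in parentheses is block diagonal with respect to the cosets $H_ig$, and its entries are $0$ or $|H_i|^{-1}$. By Lemma~\ref{colour}, each block vanishes outside a fraction $\eps\leq\min(1,\eps(H_i))$ of its rows and the corresponding columns. Its norm is thus at most $\eps^{1/p}+\eps^{1/p'}\leq2\eps(H_i)^{1/\bar p}$.
\end{proof}

\section{Construction of the group}
\label{group}

The group will be generated by vector spaces over $\F_2$, subject to Heisenberg relations. Put $\theta=|1-2/p|$, and note that $\theta<1$.

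\begin{lemma}\label{heis}
Let $W,Z_1,\dots,Z_m$ be finite vector spaces over $\F_2$, and let $k$ be an integer with $\dim W\leq32k$, $\dim Z_i\geq k$ and $m^2\leq2^{k-31}$. There is a central extension $L$ of $Z_1\oplus\dots\oplus Z_m$ by $W$, independent of $p$, in which each $Z_i$ lifts to a subgroup, and in which
\begin{equation*}
\Big\|\sum_{i\in I}E_{Z_i}(1-E_D)\Big\|\leq2|I|^\theta
\end{equation*}
for all subgroups $D\subseteq W$, all $I\subseteq\{1,\dots,m\}$ and all $1<p<\infty$.
\end{lemma}

\begin{proof}
Let $K$ be the field with $2^k$ elements. Choose $\F_2$-linear surjections $x\mapsto\bar x$ from each $Z_i$ onto $K$, and $\varpi:K^{32}\to W$. Define the bilinear maps
\begin{equation*}
\beta(x,y)=\varpi\big((\bar x^{2^l}\bar y)_{0\leq l<32}\big)\qquad(x\in Z_i,\ y\in Z_j).
\end{equation*}
Let $L$ be the set $W\times\bigoplus_iZ_i$ with the product
\begin{equation*}
(w,x)(w',x')=\Big(w+w'+\sum_{i<j}\beta(x_i,x_j'),\ x+x'\Big).
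\end{equation*}
The commutator of $x\in Z_i$ and $y\in Z_j$, for $i<j$, is $\beta(x,y)$.

Consider first $p=2$, and decompose $\ell^2(L)$ according to the characters $\chi$ of $W$. The operator in the lemma vanishes where $\chi$ is trivial on $D$. On any other summand it is a sum of orthogonal projections $P_i=E_{Z_i}$, and $\chi$ is non-trivial. We can write
\begin{equation*}
\chi(\beta(x,y))=(-1)^{\mathrm{Tr}(f(\bar x)\bar y)},
\end{equation*}
where $f$ is a non-zero polynomial over $K$ of degree at most $2^{31}$. Let $i<j$ and $x\in Z_i$. The commutation relation gives $P_j\lambda(x)P_j=0$ unless $f(\bar x)=0$. Averaging over $x$, we get
\begin{equation*}
\|P_iP_j\|^2=\|P_jP_iP_j\|\leq2^{31-k}\leq m^{-2}.
\end{equation*}
The norm of $\sum_{i\in I}P_i$ equals that of the operator matrix $(P_iP_j)_{i,j\in I}$, which is at most $2$.

On $\ell^1$ and $\ell^\infty$ the norm is at most $2|I|$. The Riesz--Thorin theorem now gives the result.
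\end{proof}

The power $|I|^\theta$ is the reason why one graph will not be enough. The coefficients of $T$ have to tend to zero as the degrees grow, and we arrange this by a branching procedure. For integers $s\geq20$ put
\begin{equation*}
n_s=50s^2,\qquad N_s=2^{10s},
\end{equation*}
and let $\mu_s$ be the least power of $2$ with $\mu_s\geq s^32^s$. Then $3\mu_s\leq4^s$. An integer $n$ \emph{belongs to stage $s$} if $n_s\leq n<n_{s+1}$.

\begin{lemma}\label{layers}
For each $s\geq20$ there is a graph $\cG_s$, with vertex set the disjoint union of finite layers $V_n$ for $n\geq n_s$, whose edges join consecutive layers and whose cycles have length at least $8$, such that $|V_{n_s}|=N_s$ and the following hold for $n$ in stage $j$.
\begin{itemize}
\item[(i)] Each vertex of $V_n$ has $2\mu_j$ neighbors in $V_{n+1}$.
\item[(ii)] If $n>n_s$, each vertex of $V_n$ has $N_j$ neighbors in $V_{n-1}$ if $n=n_j$, and $\mu_j$ neighbors in $V_{n-1}$ otherwise.
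\item[(iii)] $|V_n|$ is a power of $2$, and $|V_n|\geq N_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $V_n$ has been constructed, with $n$ in stage $j$, and let $d$ be the degree which (ii) prescribes for $V_{n+1}$. Repeat the following step $2\mu_j$ times. Partition $V_n$ into sets of size $d$, each consisting of vertices at mutual distance at least $6$ in the graph built so far, and join each set to a new vertex. A cycle through exactly one of these new vertices has length at least $8$. So does a cycle through two or more of them, since they are at mutual distance at least $4$.

It remains to see that the partitions exist. By the Hajnal--Szemer\'edi theorem~\cite{HS}, a graph on $kd$ vertices with all degrees less than $k$ can be partitioned into $k$ independent sets of size $d$. If all degrees in our graph are at most $\Delta$, then fewer than $\Delta^4$ vertices lie at distance $2$ or $4$ from a given one. As $d$ and $|V_n|$ are powers of $2$, it suffices to have $d\Delta^4\leq|V_n|$.

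Within a stage each layer is twice as large as the preceding one. While the layers of stage $s$ are built we have $d,\Delta\leq4^s$ and $|V_n|\geq N_s=4^{5s}$, as required. While the layers of a stage $j>s$ are built we have $d\leq N_j$ and $\Delta\leq2N_j$, so it is enough that $|V_n|\geq N_j^6$. The doublings in stage $j-1$ give $|V_{n_j-1}|\geq2^{100j-51}\geq N_j^7$. Hence $|V_{n_j}|\geq N_j^6$, and the other layers of stage $j$ are larger.
\end{proof}

We now define a family of \emph{sheets}. A sheet $\cS$ is a copy of one of the graphs $\cG_s$, together with a finite $\F_2$-vector space $B=B_\cS$ and a finite $\F_2$-vector space $Z_a$ for each vertex $a$. We say that $\cS$ \emph{starts} at $n_s$, write $V_n(\cS)$ for its layers, and say that a vertex of $V_n(\cS)$ has \emph{level} $n$. The groups $W_a$ and $W_{ab}$ are formed with $B_\cS$ as in section~\ref{graphs}. The rules are these.
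\begin{itemize}
\item The \emph{root} sheet is a copy of $\cG_{20}$ with $B=0$. The vertices of its first layer receive separate spaces of dimension $4^{n_{20}-1}$.
\item In every sheet, a vertex of level $n$ which is not in the first layer receives a new space of dimension $4^n$.
\item A vertex $b$ of level $n_j$ which is not in the first layer of its sheet is a \emph{branch vertex}. It has a \emph{child} sheet $\cS_b$, which is a copy of $\cG_j$ with $B_{\cS_b}=W_b$. The first layer of $\cS_b$ consists of copies $a'$ of the $N_j$ neighbors $a$ of $b$ of level $n_j-1$, and we put $Z_{a'}=Z_a$. Thus
\begin{equation}\label{copy}
W_{a'}=W_{ab}.
\end{equation}
\end{itemize}
For a vertex $a$ of level $n$, the space $W_a$ is a direct sum of spaces $Z_c$ whose dimensions are distinct powers of $4$, at most $4^n$. Hence
\begin{equation}\label{dims}
\dim Z_a\geq4^{n-1},\qquad\dim W_a\leq2\cdot4^n.
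\end{equation}
All vertices of level at most $m+1$ have degree at most $2^m$, for every $m\geq n_{20}$.

For a vertex $b$ of level $n$, let $L_b$ be the group given by Lemma~\ref{heis} with $k=4^{n-2}$, $W=W_b$ and the spaces $Z_a$. Here $a$ runs over all neighbors of $b$ if $b$ is not a branch vertex, and over the neighbors of level $n+1$ if it is.

\emph{Let $\Gamma$ be the free product of the groups $L_b$, over all vertices of all sheets, with all copies of each space $Z_a$ identified.}

We study $\Gamma$ through truncations. Let $N>n_{20}$ be an integer which is none of the $n_j$. Delete all vertices of level greater than $N$, and replace each remaining $L_b$ by the subgroup generated by $W_b$ and the remaining spaces $Z_a$. For a sheet $\cS$ starting before $N$, let $\Gamma_N(\cS)$ be the group defined in the same way as $\Gamma$, using only $\cS$ and its descendants. For the root sheet we write $\Gamma_N$.

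\begin{lemma}\label{structure}
The group $\Gamma_N(\cS)$ is the group $G$ of section~\ref{graphs} for the truncated graph of $\cS$, where
\begin{equation*}
Q_b=L_b*_{W_b}\Gamma_N(\cS_b)
\end{equation*}
if $b$ is a branch vertex, and $Q_b=L_b$ otherwise.
\end{lemma}

\begin{proof}
We use downward induction on the level at which $\cS$ starts. Condition~\eqref{indep} is clear when $Q_b=L_b$. Let $b$ be a branch vertex. By induction and Proposition~\ref{cat0}~(i), the group $\Gamma_N(\cS_b)$ contains $W_b$ as a central subgroup and contains the groups~\eqref{copy}. So $Q_b$ is defined, and
\begin{equation*}
Q_b/W_b=(L_b/W_b)*(\Gamma_N(\cS_b)/W_b).
\end{equation*}
To check~\eqref{indep}, project onto the two free factors. The first is a direct sum. In the second we apply Proposition~\ref{cat0}~(iv) to the first layer of $\cS_b$. Finally, $G$ and $\Gamma_N(\cS)$ have the same generators and relations.
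\end{proof}

Every generator and every relation of $\Gamma$ occurs in $\Gamma_N$ for large $N$. So $\Gamma$ is the direct limit of the groups $\Gamma_N$, that is, two words are equal in $\Gamma$ if and only if they are equal in $\Gamma_N$ for all large $N$. By Lemma~\ref{structure} and Proposition~\ref{cat0}~(i), each $\Gamma_N(\cS)$ embeds in $\Gamma_N$. Consequently \emph{each $L_b$ embeds in $\Gamma$}.

\section{A convolution operator which is not a pseudomeasure}
\label{operator}

Put $t_n=2^{-s}$ when $n$ belongs to stage $s$. In every sheet, a vertex $a$ of level $n$ contributes the \emph{term} $t_nE_{W_a}$, and an edge $ab$ between levels $n-1$ and $n$ contributes the term $-t_{n-1}E_{W_{ab}}$. Both are said to have level $n$. Let $T$ be the sum of all terms of all sheets.

There are $2^{200}$ terms of level $n_{20}$. An edge from level $m$ to level $m+1$ accounts for at most three terms of level $m+1$: its own, that of its endpoint and that of a copied vertex. So the number of terms is multiplied by at most $2^m$ in passing from level $m$ to level $m+1$, and
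\begin{equation}\label{count}
\text{there are at most $2^{m^2}$ terms of level $m$.}
\end{equation}
By~\eqref{dims} and~\eqref{count}, the supremum norms of the terms are summable. Thus $T$ is a well defined real function on $\Gamma$.

Fix $N$ as above. Let $T_\cS$ be the function on $\Gamma_N(\cS)$ obtained by adding the terms of level at most $N$ of $\cS$ and its descendants. Put
\begin{equation*}
\eps_m=3\cdot2^{m-4^{m-2}}.
\end{equation*}
In the next lemma the notation of section~\ref{graphs} refers to $G=\Gamma_N(\cS)$.

\begin{lemma}\label{terms}
\leavevmode
\begin{itemize}
\item[(i)] If $H$ is the group of a term of $T_\cS$ of level $m$, or if $H=Z_a$ with $a\in V_m(\cS)$, then $\eps(H)\leq\eps_m$.
\item[(ii)] Let $a\in V_n(\cS)$ and $b\in V_{n+1}(\cS)$ be adjacent. According as $G_y$ is $B$, $W_a$, $W_b$ or $W_{ab}$, the function $T_\cS^y$ is
\begin{equation*}
0,\quad t_nE_{W_a},\quad t_{n+1}E_{W_b}\quad\text{or}\quad t_nE_{W_a}+t_{n+1}(E_{W_b}-E_{W_{ab}}).
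\end{equation*}
\item[(iii)] For $b\in V_n(\cS)$ we have
\begin{equation*}
T_\cS^{q_b}=t_nE_{W_b}+t_{n-1}E_BR_b^-+t_{n+1}E_BR_b^++T_{\cS_b}.
\end{equation*}
Here $R_b^\pm$ is the sum of $E_{Z_a}(1-E_{W_b})$ over the neighbors $a$ of $b$ of level $n\pm1$. Empty sums are omitted, and $T_{\cS_b}$ is present only if $b$ is a branch vertex.
\end{itemize}
\end{lemma}

\begin{proof}
Call a term of $T_\cS$ \emph{shallow} if it comes from $\cS$ itself or from a vertex in the first layer of a child, and \emph{deep} otherwise. By~\eqref{copy}, the group of a shallow term is one of the groups $W_a$ or $W_{ab}$ of $\cS$.

A deep term $\tau E_H$ of level $m$ belongs to $T_{\cS_b}$ for a branch vertex $b$ of $\cS$ of some level $n<m$. The group $H$ contains $W_b\times Z$ for a space $Z$ of dimension $4^m$. If $a\sim b$ has level $n+1$, then $H\cap W_{ab}=W_b$ by the form of $Q_b$. If $a$ has level $n-1$, then $|W_{ab}|=2^{4^{n-1}}|W_b|$. In either case
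\begin{equation*}
[H:H\cap W_{ab}]\geq2^{4^m-4^{n-1}}\geq2^{4^{m-2}}.
\end{equation*}
By Proposition~\ref{cat0}~(ii), $H$ fixes only $q_b$. This gives (i) for deep terms.

Let $D$ be as in~\eqref{epsH}. By Proposition~\ref{cat0}~(iii), either $W_a\subseteq D$ or $W_a\cap D=B$. Hence, if $H$ is $Z_a$ or $W_a$ and $H\not\subseteq D$, then $[H:H\cap D]=|Z_a|$. If $H=W_{ab}\not\subseteq D$, the index is at least $\min(|Z_a|,|Z_b|)$. The rest of (i) follows from~\eqref{dims}.

Proposition~\ref{cat0}~(iii) also shows that $W_a\subseteq Q_b$ exactly when $a=b$ or $a\sim b$, and that $W_{ac}\subseteq Q_b$ exactly when $b\in\{a,c\}$. Consider an edge from $a\in V_n(\cS)$ to $b\in V_{n+1}(\cS)$. The total coefficient of $E_{W_{ab}}$ is $-t_{n+1}$. Indeed, $t_n=t_{n+1}$ if $b$ is not a branch vertex, and otherwise the edge contributes $-t_n=-2t_{n+1}$ and the copy $a'$ contributes $t_{n+1}$. This gives (ii). Since
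\begin{equation*}
E_{W_a}-E_{W_{ab}}=E_BE_{Z_a}(1-E_{W_b}),
\end{equation*}
it also gives (iii), where the terms of the first layer of $\cS_b$ are counted as part of $T_{\cS_b}$.
\end{proof}

\begin{proposition}\label{bounded}
$T\in CV_p(\Gamma)$ for every $1<p<\infty$.
\end{proposition}

\begin{proof}
Put
\begin{equation*}
\gamma_s=10\cdot2^{-s}\mu_s^\theta,\qquad
\rho_s=4\sum_{m\geq n_s}2^{m^2}\eps_m^{1/\bar p}.
\end{equation*}
Then $\sum_s\rho_s<\infty$. Also $\sum_s\gamma_s<\infty$, because $\mu_s<2s^32^s$ and $\theta<1$.

We first estimate the operators $R_b^\pm$ for a vertex $b$ whose level is in stage $j$. Lemma~\ref{heis} gives $\|R_b^+\|\leq4\mu_j^\theta$, and $\|R_b^-\|\leq2\mu_j^\theta$ if $b$ is not a branch vertex. If $b$ is a branch vertex, then
\begin{equation*}
R_b^-=\sum_{a'\in V_{n_j}(\cS_b)}(E_{Z_{a'}}-E_{W_{a'}}),
\end{equation*}
and we apply Proposition~\ref{local} in the group $\Gamma_N(\cS_b)$. By Proposition~\ref{cat0}~(iii), $(R_b^-)^y$ involves at most one $a'$, unless $y=q_c$ with $c$ in the second layer of $\cS_b$. In that case it is the sum of $E_{Z_{a'}}(1-E_{W_b})$ over $\mu_j$ neighbors of $c$, and Lemma~\ref{heis} applies to $L_c$ with $D=W_b\subseteq W_c$. Using Lemma~\ref{terms}~(i) and~\eqref{count} for the error, we obtain
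\begin{equation*}
\|R_b^-\|\leq2\mu_j^\theta+\rho_j.
\end{equation*}

Let $\cS$ start at $n_s$. By Lemma~\ref{terms}, $\|T_\cS^y\|\leq\gamma_j$ for some $j\geq s$, unless $y=q_b$ for a branch vertex $b$. Such a vertex has level $n_j$ with $j>s$, and
\begin{equation*}
\|T_\cS^{q_b}\|\leq\gamma_j+\rho_j+\|T_{\cS_b}\|.
\end{equation*}
Proposition~\ref{local} gives $\|T_\cS\|\leq\max_y\|T_\cS^y\|+\rho_s$. Downward induction on $s$ now yields
\begin{equation*}
\|T_\cS\|\leq\gamma_s+\rho_s+2\sum_{j>s}(\gamma_j+\rho_j).
\end{equation*}
In particular, the function $T_N$ on $\Gamma_N$ belonging to the root sheet satisfies $\|T_N\|\leq C_p$, with $C_p$ independent of $N$.

Let $F\subseteq\Gamma$ be finite, and choose words representing its elements. For large $N$ they represent distinct elements $x_N\in\Gamma_N$, $x\in F$. For the group $H$ of any term, $\unit_H(x_Ny_N^{-1})$ is eventually equal to $\unit_H(xy^{-1})$. By dominated convergence, $T_N(x_Ny_N^{-1})\to T(xy^{-1})$. So the compression of $T$ to $\ell^p(F)$ has norm at most $C_p$, for every $F$.
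\end{proof}

It remains to construct the functional. For a sheet $\cS$ starting at or before $n$, put
\begin{equation*}
f_n^\cS=\frac1{|V_n(\cS)|}\sum_{a\in V_n(\cS)}\unit_{W_a}.
\end{equation*}
Give the root sheet the weight $w=1$, and put $w(\cS_b)=w(\cS)/|V_n(\cS)|$ for a branch vertex $b\in V_n(\cS)$. At each level $n_j$ with $j>20$, every earlier sheet acquires children of total weight equal to its own. Hence, for $n$ in stage $s$, the sheets starting at or before $n$ have total weight $2^{s-20}$. Summing over these sheets, define the finitely supported function
\begin{equation*}
u_n=\sum_\cS w(\cS)\,\big(f_n^\cS-\unit_{B_\cS}\big)
\end{equation*}
on $\Gamma$.

\begin{lemma}\label{telescope}
\leavevmode
\begin{itemize}
\item[(i)] If $p\neq2$, then $\sum_n\trip u_{n+1}-u_n\trip_p<\infty$.
\item[(ii)] $\|u_n\|_\infty\to0$ as $n\to\infty$.
\item[(iii)] $\dual T{u_{n_s+2}}\to2^{-20}$ as $s\to\infty$.
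\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $n$ be in stage $s$, and let $\cS$ start at or before $n$. Let $h$ be the average of $\unit_{W_{ab}}$ over the edges of $\cS$ between levels $n$ and $n+1$. Corollary~\ref{check}, applied inside $L_a$ for each $a\in V_n(\cS)$, gives
\begin{equation*}
\trip h-f_n^\cS\trip_p\leq\frac1{2r_p\mu_s}.
\end{equation*}
If $n+1\neq n_{s+1}$, the same corollary, applied inside $L_b$ for each $b\in V_{n+1}(\cS)$, gives
\begin{equation*}
\trip h-f_{n+1}^\cS\trip_p\leq\frac1{r_p\mu_s}.
\end{equation*}
If $n+1=n_{s+1}$, then by~\eqref{copy} we have instead the identity
\begin{equation*}
h=f_{n+1}^\cS+\frac1{|V_{n+1}(\cS)|}\sum_{b\in V_{n+1}(\cS)}\big(f_{n+1}^{\cS_b}-\unit_{B_{\cS_b}}\big).
\end{equation*}
Multiply by $w(\cS)$ and sum over $\cS$. In both cases
\begin{equation*}
\trip u_{n+1}-u_n\trip_p\leq2^{s-20}\frac2{r_p\mu_s}\leq\frac1{r_ps^3}.
\end{equation*}
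Since stage $s$ has $100s+50$ levels, the series converges.

(ii) For a fixed sheet, the sets $W_a\setminus B_\cS$ with $a\in V_n(\cS)$ are pairwise disjoint. This holds in $\Gamma_N$ for all large $N$ by Proposition~\ref{cat0}~(iii), and hence in $\Gamma$. For $n$ in stage $s$ we get $\|u_n\|_\infty\leq2^s/N_s=2^{-9s}$.

(iii) Let $a\in V_{n_s+2}(\cS)$ and $g\in W_a\setminus B_\cS$. We claim that the only terms whose groups contain $g$ are those of $a$ and of the edges at $a$. It suffices to prove this in $\Gamma_N$ for all large $N$.

Neither $a$ nor any of its neighbors is a branch vertex. So Proposition~\ref{cat0}~(iii) proves the claim for the terms of $\cS$ and its descendants. It also shows that $g\notin W_c$ for all $c$ in the first layer of $\cS$. Suppose now that $\cS$ is the child of a vertex $b$ of a sheet $\cS'$. By~\eqref{copy} and the form of $Q_b$, the element $g$ lies in none of the groups $W_{cb}$ of $\cS'$. By Proposition~\ref{cat0}~(ii), it fixes only the point $q_b$ of the complex $Y$ of $\cS'$. Hence $g$ lies in no group $W_c$ or $W_{cd}$ of $\cS'$, and in no group of a term descending from another branch vertex of $\cS'$. Repeating this argument up to the root proves the claim.

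The claim gives
\begin{equation*}
\dual T{\unit_{W_a}-\unit_{B_\cS}}=2^{-s}\Big(1-\frac1{|Z_a|}\Big)\Big(1-\sum_{b\sim a}\frac1{|Z_b|}\Big).
\end{equation*}
By~\eqref{dims} the two factors in parentheses tend to $1$, uniformly in $a$ and $\cS$. As the total weight is $2^{s-20}$, (iii) follows.
\end{proof}

\begin{theorem}\label{main}
For every $1<p<\infty$ with $p\neq2$ we have $T\in CV_p(\Gamma)\setminus PM_p(\Gamma)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{bounded}, $T\in CV_p(\Gamma)$. The functionals $S\mapsto\dual S{u_n}$ are weak$^*$ continuous on the weak$^*$ closed space $CV_p(\Gamma)$. By Lemma~\ref{telescope}~(i) they converge in norm to a functional $\omega$, which is therefore weak$^*$ continuous as well. By Lemma~\ref{telescope}~(ii),
\begin{equation*}
\omega(\lambda(g))=\lim_{n\to\infty}u_n(g)=0\qquad(g\in\Gamma),
\end{equation*}
so $\omega$ vanishes on $PM_p(\Gamma)$. But $\omega(T)=2^{-20}$ by Lemma~\ref{telescope}~(iii).
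\end{proof}

\begin{corollary}\label{fp}
Let $G$ be a discrete group containing $\Gamma$, and extend $T$ by zero. Then $T\in CV_p(G)$ for all $1<p<\infty$, and $T\notin PM_p(G)$ for $p\neq2$. The group $G$ can be chosen finitely presented.
\end{corollary}

\begin{proof}
Extension by zero preserves the norm. Compression from $\ell^p(G)$ to $\ell^p(\Gamma)$ is weak$^*$ continuous, and it sends each translation either to a translation or to $0$. So it maps $PM_p(G)$ into $PM_p(\Gamma)$, and Theorem~\ref{main} applies.

Every choice made in section~\ref{group} is a choice among finitely many objects, subject to a decidable condition. If we always take the first admissible one, then $\Gamma$ has a recursively enumerable presentation. By Higman's theorem~\cite{Hig}, every countable group with such a presentation embeds in a finitely presented group.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

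\bibitem{Cow} M.~Cowling, The predual of the space of convolutors on a locally compact group, \emph{Bull. Austral. Math. Soc.} 57 (1998), 409--414.

\bibitem{CH} M.~Cowling and U.~Haagerup, Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one, \emph{Invent. Math.} 96 (1989), 507--549.

\bibitem{DS} M.~Daws and N.~Spronk, On convoluters on $L^p$-spaces, \emph{Studia Math.} 245 (2019), 15--31.

\bibitem{DCH} J.~De Canni\`ere and U.~Haagerup, Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups, \emph{Amer. J. Math.} 107 (1985), 455--500.

\bibitem{Del} P.~Delsarte, Bilinear forms over a finite field, with applications to coding theory, \emph{J. Combin. Theory Ser. A} 25 (1978), 226--241.

\bibitem{Der} A.~Derighetti, \emph{Convolution operators on groups}, Springer, 2011.

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz, Cohomology of buildings and their automorphism groups, \emph{Invent. Math.} 150 (2002), 579--627.

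\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.} 179 (2010), 303--347.

\bibitem{Eym} P.~Eymard, Alg\`ebres $A_p$ et convoluteurs de $L^p$, \emph{S\'eminaire Bourbaki} 1969/70, expos\'e 367.

\bibitem{Far} D.~S. Farley, Proper isometric actions of Thompson's groups on Hilbert space, \emph{Int. Math. Res. Not.} (2003), 2409--2414.

\bibitem{FT} A.~Fig\`a-Talamanca, Translation invariant operators in $L^p$, \emph{Duke Math. J.} 32 (1965), 495--501.

\bibitem{HK} U.~Haagerup and J.~Kraus, Approximation properties for group $C^*$-algebras and group von Neumann algebras, \emph{Trans. Amer. Math. Soc.} 344 (1994), 667--699.

\bibitem{HSS} U.~Haagerup, T.~Steenstrup and R.~Szwarc, Schur multipliers and spherical functions on homogeneous trees, \emph{Internat. J. Math.} 21 (2010), 1337--1382.

\bibitem{HS} A.~Hajnal and E.~Szemer\'edi, Proof of a conjecture of P.~Erd\H{o}s, in \emph{Combinatorial theory and its applications II}, North-Holland, 1970, 601--623.

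\bibitem{Her} C.~Herz, Harmonic synthesis for subgroups, \emph{Ann. Inst. Fourier} 23 (1973), 91--123.

\bibitem{Hig} G.~Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.

\bibitem{Laf} V.~Lafforgue, Un renforcement de la propri\'et\'e (T), \emph{Duke Math. J.} 143 (2008), 559--602.

\bibitem{LdlS} V.~Lafforgue and M.~de la Salle, Noncommutative $L^p$-spaces without the completely bounded approximation property, \emph{Duke Math. J.} 160 (2011), 71--116.

\bibitem{Opp} I.~Oppenheim, Banach property (T) for $SL_n(\Z)$ and its applications, \emph{Invent. Math.} 234 (2023), 893--930.

\bibitem{Osa} D.~Osajda, Small cancellation labellings of some infinite graphs and applications, \emph{Acta Math.} 225 (2020), 159--191.

\bibitem{Pis} G.~Pisier, Holomorphic semi-groups and the geometry of Banach spaces, \emph{Ann. of Math.} 115 (1982), 375--392.

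\bibitem{Ste} T.~Steenstrup, Fourier multiplier norms of spherical functions on the generalized Lorentz groups, arXiv:0911.4977.

\bibitem{Ver} I.~Vergara, The $p$-approximation property for simple Lie groups with finite center, \emph{J. Funct. Anal.} 273 (2017), 3463--3503.

\end{thebibliography}

\end{document}
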